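\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\M}{\mathfrak M}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\Rs}{{}^*\R}
\newcommand{\Rpow}{\R_{\rm an}^{\R}}
\newcommand{\Radm}{\R_{\rm adm}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{{\sc Remark}}
\newtheorem{example}[thm]{{\sc Example}}

\begin{document}

\title[Integrals of functions with real powers]{O-minimality of parameter integrals of functions with real powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

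\begin{abstract}
We show that the parameter integrals, in any number of variables, of functions definable in $\Rpow$ are all definable in one o-minimal expansion of the real field. No arithmetic condition is imposed on the exponents.
\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the tameness of integrals
\begin{equation}\label{integral}
F(x)=\int_{\R^l} f(x,y)\,dy
\end{equation}
in which $f$ is built from restricted analytic functions and powers with arbitrary real exponents, i.e. is definable in the structure $\Rpow$ (cf. \cite{Miller}). A typical case is the volume of a set given by inequalities $\prod_i|P_i(x,y)|^{\lambda_i}\le 1$, with polynomials $P_i$ and real $\lambda_i$. We prove that all these functions $F$ are definable in a single o-minimal structure. It follows, for instance, that the sets $\{F>c\}$, $c\in\R$, have finitely many connected components and fall into finitely many homeomorphism types.

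For rational exponents, Comte, Lion and Rolin showed that $F$ is a polynomial in subanalytic functions and their logarithms (cf. \cite{LR2}, \cite{CLR}). Cluckers and Miller proved that such polynomials are stable under integration (cf. \cite{CM}; see \cite{CCRS} for irrational powers which occur only as factors of the integrand). When irrational powers enter the domain of integration or the arguments of an analytic function, termwise integration produces small divisors. Soufflet controlled them under a Diophantine condition, and Kaiser treated all real algebraic exponents (cf. \cite{Soufflet}, \cite{Kaiser}). In those cases the resulting series converge and $F$ is definable in $\R_{\rm an,exp}$. As far as we know, it has remained open whether any o-minimal structure contains the integrals for all real exponents. In the language of \cite{Kaiser}, this is the question whether Lebesgue measure is tame for $\Rpow$.

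For Liouville exponents the expansion of $F$ in powers and logarithms can diverge. Kaiser, Rolin and Speissegger constructed an o-minimal structure from divergent expansions without logarithms (cf. \cite{KRS}). However, in a double integral the coefficient of a logarithm may itself be a divergent series (cf. Example \ref{example}). Expansions with logarithms occur in Ilyashenko's work on limit cycles, and Hardy fields of germs in one variable which contain them were constructed in \cite{Speissegger}, \cite{GKS}. Our main technical result is that functions of several variables with such expansions, which we call admissible, generate an o-minimal structure.

The proof does not use resolution of singularities. Given a point in an ultrapower of $\R^n$, we build a field of analytic germs around it, adjoining one coordinate or one exponential at a time. The germs may take values in Banach spaces, and this takes care of the analytic parameters. The delicate point is to show that a germ with zero expansion vanishes. For this we fill its domain with curves along which the Phragm\'en--Lindel\"of principle applies.

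Section \ref{sectionadm} contains the two published theorems on which we rely and the definition of admissible functions. Their o-minimality is proved in section \ref{sectionsystems} (Theorem \ref{ominimal}). In section \ref{sectionintegrals} we express the integrals (\ref{integral}) through admissible functions and obtain the main result (Theorem \ref{main}). The exponents are arbitrary but fixed. Integrands definable in $\R_{\rm an,exp}$, and in particular variable exponents, are not covered.

\section{Admissible functions and o-minimal structures}\label{sectionadm}

An expansion of the real field is {\it o-minimal} if every subset of $\R$ which is definable in it, with parameters, is a finite union of points and intervals. The structure $\Rpow$ is generated by the restrictions of analytic functions to compact boxes and by the functions $x^\lambda$ ($x>0$, $\lambda\in\R$). We call the sets and functions definable in it {\it power-subanalytic}. Such functions are given piecewise by terms (cf. \cite{Miller}), and they satisfy the preparation theorem of Lion and Rolin for $x^\lambda$-functions (cf. \cite{LR1}).

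\begin{thm}\label{preparation}
Let $f_1,\dots,f_k$ be power-subanalytic functions on a set $X\subset\R^n\times\R$. Then $X$ has a finite partition into power-subanalytic cells such that, on each cell which is not a graph over its projection to $\R^n$,
$$f_i(x,y)=b_i(x)\,\tilde y^{\rho_i}\,U_i(\psi(x,y)),\qquad \tilde y=|y-\theta(x)|.$$
Here $\rho_i\in\R$, the function $y-\theta(x)$ has constant non-zero sign, and $\psi$ is a bounded map with components of the form $b(x)\tilde y^{\lambda}$, $\lambda\in\R$. The functions $\theta,b_i,b$ are power-subanalytic, and $U_i$ is positive and analytic near the closure of the image of $\psi$.
\end{thm}

The second result which we need is a criterion for o-minimality.

\begin{thm}\label{criterion}
For each $n$ let $\mathfrak F_n$ be an algebra of real analytic functions on $\R^n$ containing the polynomials. Assume that this family is stable under partial derivatives, composition, and reciprocals of nowhere vanishing functions. If the zero set of each function in the family has finitely many connected components, then the family generates an o-minimal expansion of the real field.
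\end{thm}

This combines theorems of Lion and Wilkie. By \cite{Lion}, if every square system of equations in such a family has finitely many non-singular solutions, then the number of components of the fibers of each map in the family is uniformly bounded. By the theorem of the complement \cite{Wilkie}, such bounds imply o-minimality.

Now we introduce the functions to which the criterion will be applied. For $C\ge0$ let
$$\Omega_C=\{w\in\C:\ \re w>C(1+|\im w|^{1/2})\}.$$
Thus $\Omega_0$ is the right half-plane. Banach spaces are real, and $B_\C$ is the complexification of $B$. A holomorphic map is {\it real} if it commutes with conjugation.

\begin{defn}
A holomorphic map $G:\Omega_C^m\to B_\C$ is {\it admissible} if for every $a>0$ it is a finite sum of terms
\begin{equation}\label{term}
w^\beta e^{-\alpha\cdot w}h(w),\qquad \beta\in\N^m,\quad \alpha\in[0,\infty)^m,
\end{equation}
where $h$ is real, holomorphic and bounded, and depends only on those $w_i$ for which $\alpha_i\ge a$. Such a sum is a {\it decomposition of order $a$}.
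\end{defn}

Let $U\subset\C^N$ be open and stable under conjugation, and let $B$ consist of the real bounded holomorphic functions on $U$. In this case we write $g(w,z)$ for $G(w)(z)$ and speak of an admissible function on $\Omega_C^m\times U$, with {\it analytic variables} $z$.

\begin{lem}\label{basic}
{\rm (a)} The partial derivatives of an admissible map on $\Omega_C^m$ are admissible on $\Omega_{C'}^m$ for every $C'>C$.

{\rm (b)} In a decomposition of $G$ of order $a>\alpha$, the coefficient $G_{\alpha,i}$ of $w_m^ie^{-\alpha w_m}$ does not depend on the decomposition. It is an admissible map on $\Omega_C^{m-1}$.

{\rm (c)} Let $g$ be admissible on $\Omega_C^m\times U$, let $M$ be an $m\times l$ matrix with non-negative entries, and let $\Theta,c$ be real bounded holomorphic maps on $U'$. If $(v,z)\mapsto(Mv+\Theta(z),c(z))$ sends $\Omega_{C'}^l\times U'$ into $\Omega_C^m\times U$, then $g(Mv+\Theta(z),c(z))$ is admissible.

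{\rm (d)} If $g$ is admissible on $\Omega_C^m\times U\times\{|\zeta|<2\epsilon\}$, then $g(w,z,\pm\epsilon e^{-w_j})$ is admissible.
\end{lem}

\begin{proof}
Part (a) follows from Cauchy's estimates, since $\Omega_{C'}$ is at positive distance from the complement of $\Omega_C$. In (b), $G_{\alpha,i}$ is a coefficient of the asymptotic expansion of $G$ as $w_m\to+\infty$, so it is unique. A decomposition of $G$ of large order gives one of $G_{\alpha,i}$ of the same order.

In (c), the factor $h$ of a term (\ref{term}) depends on $v_j$ only if $M_{ij}>0$ for some $i$ with $\alpha_i\ge a$. The exponent of $e^{-v_j}$ is then at least $a$ times the least positive entry of $M$. For (d), apply to each factor $h$ Taylor's formula in $\zeta$, with a remainder of order at least $a$.
\end{proof}

We denote by $\Radm$ the expansion of the real field by the restrictions of all admissible functions on $\Omega_C^m\times U$ to the sets $[r,\infty)^m\times Q$, where $r>C$ and $Q\subset U$ is a compact real box. The case $m=0$ gives the restricted analytic functions, and $e^{-w}$ is admissible. Hence $\Radm$ expands $\R_{\rm an,exp}$, and therefore also $\Rpow$.

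\section{Admissible functions and asymptotic systems}\label{sectionsystems}

In this section we prove that $\Radm$ is o-minimal. A map between Banach spaces is called analytic if locally it is the sum of a normally convergent series of bounded multilinear maps. Such maps are stable under composition, satisfy the implicit function theorem, and extend locally to the complexifications (cf. \cite{BS}). We write $B\{z\}_r$ for the Banach space of series $\sum b_iz^i$ with $b_i\in B$ and $\sum\|b_i\|r^i<\infty$.

\subsection{Asymptotic systems and adjunction of a coordinate}

Let $\F$ be a filter on $\R^d$ with a basis of non-empty connected open sets. We consider germs along $\F$ of analytic maps into Banach spaces, and limits are taken along $\F$. A germ is {\it small} if it tends to $0$.

\begin{defn}
An {\it asymptotic system}, or simply a {\it system}, on $\F$ consists of a group $\M$ of positive scalar germs, called {\it monomials}, and of a vector space $\A(B)$ of $B$-valued germs for each Banach space $B$, subject to the following conditions.
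\begin{enumerate}
\item[(A1)] $\M$ is divisible, and each $\m\neq1$ in $\M$ tends to $0$ or to $\infty$.
\item[(A2)] $\A(B)$ contains the constants and is stable under multiplication by $\M$, and $\A(B\times B')=\A(B)\times\A(B')$.
\item[(A3)] If $F\in\A(B)$ tends to $b$ and $\Phi$ is a $B'$-valued map analytic near $b$, then $\Phi(F)\in\A(B')$.
\item[(A4)] Each non-zero $F\in\A(B)$ equals $\m(\bar F+o(1))$ with $\m\in\M$ and $\bar F\in B\setminus\{0\}$. We call $\bar F$ the {\it leading coefficient}.
\end{enumerate}
\end{defn}

By (A4) a bounded element has a limit. Factoring out monomials and applying (A3), one sees that $\A$ is stable under bounded multilinear maps. In the same way $k=\A(\R)$ is an ordered field, whose positive elements have roots of all orders. Also, if the values of $P\in\A(B)$ are analytic functions on a fixed polydisc, for instance elements of $B'\{z\}_r$, and $\zeta$ is a small tuple in $k$, then $P(\zeta)$ belongs to $\A$.

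The first example is the system $\HH_0$ of convergent Puiseux series $s^q\Phi(s^{-1/N})$ at $s=+\infty$, with monomials $s^\Q$.

Fix an ultrapower $\Rs$ of $\R$. A {\it point} of the system is an element $p\in\Rs^d$ which lies in the extension of every member of $\F$. The map $c\mapsto c(p)$ embeds the ordered field $k$ into $\Rs$, and $c$ is small if and only if $c(p)$ is infinitesimal.

Suppose that $t^*\in\Rs$ is not in the image of $k$. The {\it bands}
$$\{(x,t):\ x\in V,\ \phi_1(x)<t<\phi_2(x)\},$$
where $V\in\F$, $\phi_i\in k\cup\{\pm\infty\}$ and $\phi_1(p)<t^*<\phi_2(p)$, generate a filter $\F'$ on $\R^{d+1}$ with a basis of connected open sets. We distinguish two cases.

{\it Case 1.} For some $\phi\in k$, all the ratios $(t^*-\phi(p))/\m(p)$, $\m\in\M$, are infinite or infinitesimal. Fix such a $\phi$, put $\n=|t-\phi|$ and $\M'=\M\,\n^\Q$, and let $Z$ be the set of small elements of $\M'$.

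{\it Case 2.} There is no such $\phi$. Put $\M'=\M$, and let $Z$ be the set of germs $(t-\phi)/\m$, with $\phi\in k$ and $\m\in\M$, which are infinitesimal at $(p,t^*)$.

In both cases $\M'$ satisfies (A1) and the elements of $Z$ are small along $\F'$, because the inequalities expressing this define bands. Let $\A'(B)$ consist of the germs
\begin{equation}\label{expression}
\m\,\Phi(F,\zeta_1,\dots,\zeta_n),
\end{equation}
where $\m\in\M'$, $\zeta_i\in Z$, $F$ is a small element of some $\A(B_0)$, and $\Phi$ is a $B$-valued map analytic near $0$. The proof of the next proposition adapts familiar arguments for $\R_{\rm an}$ (cf. \cite{DMM}, \cite{LR1}).

\begin{prop}\label{adjunction}
$\A'$ is a system on $\F'$ with monomials $\M'$ and point $(p,t^*)$. It contains $\A$ and the coordinate $t$.
\end{prop}

\begin{proof}
To form the sum or the pair of two expressions (\ref{expression}), factor out the larger monomial. This gives (A2), and $\A\subset\A'$ by (A4). In Case 1 we have $t=\phi\pm\n$. In Case 2 we have $t=\m(c+\zeta)$ with $\m\in\M$, $c\in\R$, $\zeta\in Z$. So $t\in\A'(\R)$.

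Call (\ref{expression}) {\it reduced} if $\Phi(0)\ne0$. It suffices to show that each non-zero element has a reduced expression. Indeed, this gives (A4). If the element has a finite limit, then its monomial is $1$ or small and can be absorbed into $\Phi$, which gives (A3).

For small $r$, the series $\Phi(F,z)$ in one variable $z$ belongs to $\A(B\{z\}_r)$ by (A3). Let $P=\sum P_iz^i$ be any non-zero element of $\A(B\{z\}_r)$. Write $P=\m_0(\bar P+o(1))$ and let $\nu$ be the order of $\bar P$ at $z=0$. Then
\begin{equation}\label{weierstrass}
P(z)=\sum_{i<\nu}P_iz^i+\m_0z^\nu\big(\bar P(z)/z^\nu+E(z)\big),
\end{equation}
where $P_i\in\A(B)$ and $E\in\A(B\{z\}_r)$ is small.

In Case 1, choose $N$ with $\zeta_i\in\M\,\n^{a_i/N}$ for integers $a_i$. Let $\zeta_+$ (resp. $\zeta_-$) be the largest of the monomials $\zeta_i^{1/|a_i|}$ with $a_i>0$ (resp. $a_i<0$); it is omitted if there is no such $i$. Each $\zeta_i$ is a bounded element of $\M$ times a power of $\zeta_+$ or of $\zeta_-$. After enlarging $F$ we may therefore assume that our element is $\m\Phi(F,\zeta_+,\zeta_-)$. The product $\zeta_+\zeta_-$ is a small element of $\M$. Separating the terms $\zeta_+^i\zeta_-^j$ with $i\ge j$ from the others, we get
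$$\Phi(F,\zeta_+,\zeta_-)=P(\zeta_+)+\zeta_-Q(\zeta_-),\qquad P,Q\in\A(B\{z\}_r).$$
By (\ref{weierstrass}) this is a finite sum of reduced expressions whose monomials involve distinct powers of $\n$. Factoring out the largest monomial gives a reduced expression.

In Case 2, let $\zeta$ be one of the $\zeta_i=(t-\phi_i)/\m_i$ with least $\m_i$. Then $\zeta_i=a_i+b_i\zeta$ with $a_i\in k$ small and $b_i\in\M$ bounded. So our element is $P(\zeta)$, with $P$ as above. If $\nu=0$, then (\ref{weierstrass}) is a reduced expression. We show that if $\nu>0$, then $\nu$ can be lowered by changing $P$ and $\zeta$.

Choose a bounded linear form $\ell$ on $B$ with $\ell(\bar P_\nu)\ne0$. The function $\ell(\bar P^{(\nu-1)})$ has a simple zero at $0$. By the implicit function theorem and (A3), $\ell(P^{(\nu-1)}(a))=0$ for a small $a\in k$. Replace $\zeta$ by $\zeta-a$ and $P(z)$ by $P(a+z)$, decreasing $r$. This does not change $\bar P$, and now $\ell(P_{\nu-1})=0$.

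Since we are in Case 2, $\zeta=\m(c+\zeta')$ with $\m\in\M$ small, $c\in\R\setminus\{0\}$ and $\zeta'\in Z$. Consider $Q(z)=P(\m z)$ as an element of $\A(B\{z\}_{2|c|})$. By (\ref{weierstrass}),
$$Q(z)=\sum_{i<\nu}P_i\m^iz^i+\m_0\m^\nu(\bar P_\nu z^\nu+o(1)).$$
Hence $\bar Q$ is a non-zero polynomial of degree at most $\nu$, with $\bar Q_\nu\in\{0,\bar P_\nu\}$ and $\ell(\bar Q_{\nu-1})=0$. If it vanished to order $\nu$ at $c$, it would be $\bar P_\nu(z-c)^\nu$, contrary to the last equality. Thus the representation $Q(c+\zeta')$ of our element has lower order.
\end{proof}

\subsection{Adjunction of an exponential}

Let $j\ge1$, and suppose that a system $\A$ satisfies the following conditions.
\begin{enumerate}
\item[(E1)] $k$ contains germs $v_0=s,v_1,\dots,v_j$, with $s\to+\infty$ and $v_i>sv_{i-1}$ for $1\le i\le j$.
\item[(E2)] $\A$ contains $G(v_1,\dots,v_{j-1})$ for every admissible map $G$ in $j-1$ variables.
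\item[(E3)] Every monomial is $o(e^{\epsilon v_j})$ for every $\epsilon>0$.
\end{enumerate}
Put $v=v_j$. We define $\A[v]$ to be the family of germs obtained in finitely many steps from $\A$ and from the germs $G(v_1,\dots,v_j)$, with $G$ admissible. The steps allowed are linear combinations, forming pairs and taking their components, multiplication by elements of $\M e^{\R v}$, and the substitutions in (A3).

A germ $F$ has the {\it expansion} $\sum_{\alpha\in\R}F_\alpha e^{-\alpha v}$, with $F_\alpha\in\A(B)$, if for every $a$ only finitely many $F_\alpha$ with $\alpha\le a$ are non-zero and
\begin{equation}\label{expansion}
F=\sum_{\alpha\le a}F_\alpha e^{-\alpha v}+o(|e^{-av}|).
\end{equation}
The coefficients are unique by (A4) and (E3).

\begin{lem}\label{expansions}
Every element of $\A[v]$ has an expansion. If only the zero germ has zero expansion, then $\A[v]$ is a system with monomials $\M e^{\R v}$.
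\end{lem}

\begin{proof}
By Lemma \ref{basic}(b) and (E2), the germ $G(v_1,\dots,v_j)$ has an expansion with coefficients
\begin{equation}\label{coefG}
\sum_i v^i\,G_{\alpha,i}(v_1,\dots,v_{j-1}).
\end{equation}
Among the steps, only (A3) needs comment. If $F$ has an expansion and tends to $b$, then $F_\alpha=0$ for $\alpha<0$, $F_0\to b$, and $F-F_0=O(|e^{-\epsilon v}|)$ for some $\epsilon>0$. Taylor's formula at $F_0$ gives an expansion of $\Phi(F)$. Its coefficient for $\alpha=0$ is $\Phi(F_0)$, and for $\alpha>0$ it is the finite sum
\begin{equation}\label{coefPhi}
\sum_{n\ge1}\frac1{n!}\sum_{\substack{\alpha_1+\dots+\alpha_n=\alpha\\ \alpha_i>0}}D^n\Phi(F_0)(F_{\alpha_1},\dots,F_{\alpha_n}).
\end{equation}
These germs lie in $\A$, since the maps $D^n\Phi$ are analytic. Finally, (A1) follows from (E3), (A2) and (A3) hold by construction, and the first non-zero term of an expansion gives (A4).
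\end{proof}

\subsection{Systems in one variable}

We first verify the hypothesis of Lemma \ref{expansions} for $d=1$. The use of the Phragm\'en--Lindel\"of principle for this purpose is due to Ilyashenko (cf. \cite{Ilyashenko}). Iterated constructions close to the one in this subsection appear in \cite{Speissegger}, \cite{GKS}, and continuation of inverse functions is studied in \cite{KS}.

A {\it wide domain} is a set $\{re^{i\theta}: r>R,\ |\theta|<\pi/2-\eta(r)\}$, where $R>0$ and $\eta:[R,\infty)\to(0,1)$ is continuous and non-increasing, with $\int^\infty\eta(r)\,dr/r<\infty$. Wide domains form a filter basis, and complex asymptotic statements refer to this filter. Each $\Omega_C$ contains a wide domain.

\begin{lem}\label{PL}
Let $F$ be bounded and holomorphic on a wide domain. If $F(r)=O(e^{-ar})$ as $r\to+\infty$ for every $a$, then $F=0$.
\end{lem}

\begin{proof}
For a half-plane this is classical; vector-valued maps are handled by applying linear forms. Put $c_n=13\,\eta(2^{n-1})$ and choose $n_0$ with $2^{n_0-1}>R$ and $\sum_{n\ge n_0}c_n\le1/2$. For $\re z>2^{n_0}$ let
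$$\Psi(z)=z+\sum_{n\ge n_0}c_n\frac{2^nz}{z+2^n}.$$
All summands have positive real part, and $|z|/2\le|\Psi(z)|\le3|z|/2$. If $2^n\le|z|<2^{n+1}$, then $\re\,(z/(z+2^n))\ge1/4$, and so
$$\cos\arg\Psi(z)\ge c_n/12>\eta(|\Psi(z)|).$$
Thus $\Psi$ maps the half-plane into the given domain. Since $\Psi(r)\ge r$ for real $r$, we get $F\circ\Psi=0$.
\end{proof}

Recall that in a Hardy field, i.e. a differential field of real germs at $+\infty$, every element is eventually monotone.

\begin{lem}\label{inversion}
Let $k$ be a Hardy field of analytic germs, and let $\tau,v\in k$ satisfy $\tau\to+\infty$ and $v/\tau\to+\infty$. Suppose that the elements of $k$, as functions of $\tau$, continue to wide domains, and that small elements remain small along wide domains. Then $\tau$, as a function of $v$, has a continuation which maps a suitable wide domain into any prescribed one, and $\re\tau=o(\re v)$.
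\end{lem}

\begin{proof}
Put $\xi=\log\tau$, $\partial=d/d\xi$, $q=d\xi/d\log v$ and $\sigma=1-q$. Then $q,\sigma\in k$ and $0<q<1$. Since $q$ is bounded, $\partial q\to0$. We also have $\partial\sigma/\sigma\to0$. Indeed, the limit is not positive because $\sigma$ is bounded. If it were negative, $\sigma$ would decay exponentially in $\xi$, and $\log(v/\tau)=\int(\sigma/q)\,d\xi$ would be bounded.

Shrink the prescribed wide domain $W$, with function $\eta$, so that on it $q$ and $\sigma$ are holomorphic without zeros, $|q|<2$, and $|\partial q|,|\partial\sigma/\sigma|<1/10$. For large real $x$, let $\xi_0,q_0,\sigma_0$ be the values at $\log v=x$. We continue $\xi$ to $\log v=x+iy$ by solving $d\xi/dy=iq(\xi)$, and by symmetry we take $0\le y<\pi/2$. As long as $e^\xi\in W$, the $y$-derivatives of $\log q$ and $\log\sigma$ have modulus at most $1/5$. Hence $\re q>0$ and $\sigma_0/2\le\re\sigma\le2\sigma_0$, which gives
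\begin{equation}\label{path}
|\re\xi-\xi_0|\le\pi,\qquad 0\le\im\xi\le(1-\sigma_0/2)y,\qquad y-\im\xi\le4\sigma_0.
\end{equation}
If $\lim\sigma>0$, then (\ref{path}) confines $e^\xi$ to a compact subset of $W$, once $x$ is large. If $\sigma\to0$, then $\xi_0-\pi\ge x/2$ for large $x$, and the same holds on each compact interval of values $y<\pi/2-\eta(e^{x/2})$. In both cases the solution exists for $v$ in a wide domain, and $\tau=e^\xi$ stays in $W$. It is holomorphic in $x+iy$, being given by the flow of a holomorphic vector field.

Let $\kappa(x)=e^{\xi_0-x}$, which tends to $0$. The germ $\kappa\sigma_0=-d\kappa/dx$ is positive, integrable in $x$ and eventually monotone. Hence for every $A>0$ the inequality $\cos y>A\kappa\sigma_0$ holds on a wide domain. There (\ref{path}) yields
$$0<\re\tau\le e^\pi\kappa\,|v|\,(\cos y+4\sigma_0)\le e^\pi(\kappa+4/A)\re v.\qedhere$$
\end{proof}

\begin{prop}\label{ray}
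Start with $\HH_0$ and $v_0=s$. For $j=1,2,\dots$ choose $v_j\in\HH_{j-1}(\R)$ with $v_j>sv_{j-1}$, and put $\HH_j=\HH_{j-1}[v_j]$. Then only the zero element of $\HH_j$ has zero expansion, and $\HH_j$ is a system.
\end{prop}

\begin{proof}
We prove this by induction, together with the following assertions, in which germs are regarded as functions of $v_j$.
\begin{enumerate}
\item[(i)] $\HH_j$ is stable under $d/ds$.
\item[(ii)] Each element of $\HH_j$ continues to a wide domain and is $O(|e^{Cv_j}|)$ there, for some $C$. Small elements remain small along wide domains.
\item[(iii)] For $i\le j$, the function $v_i$ maps a suitable wide domain into any prescribed one.
\end{enumerate}
They are clear for $j=0$. Assume them for $j-1$. Then $\HH_{j-1}$ satisfies (E1)--(E3), and Lemma \ref{inversion} applies to $\tau=v_{j-1}$ and $v=v_j$. It gives (iii). It also shows that the elements of $\HH_{j-1}$ continue to wide domains in $v$, that they are $o(|e^{\epsilon v}|)$ for every $\epsilon>0$, and that small ones remain small.

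Let $G$ be admissible on $\Omega_C^j$. By (iii), $(v_1,\dots,v_j)\in\Omega_C^j$ for $v$ in a wide domain. The decompositions (\ref{term}) then show that (\ref{expansion}) holds for $G(v_1,\dots,v_j)$ along wide domains. The proof of Lemma \ref{expansions} now applies along this filter, with $\Phi$ replaced by its holomorphic extension. So every $F\in\HH_j(B)$ continues to a wide domain and satisfies (\ref{expansion}) along wide domains. This gives (ii). If the expansion of $F$ is zero, then $F=0$ by Lemma \ref{PL}. Hence $\HH_j$ is a system. Finally, (i) follows from the chain rule and Lemma \ref{basic}(a).
\end{proof}

We call $\HH_j$ the {\it ray system} of $(v_1,\dots,v_j)$.

\subsection{Systems in several variables and finiteness}

For positive elements of $\Rs$ we write $u\ll u'$ if $u/u'$ is infinitesimal.

\begin{prop}\label{tower}
Let $1\ll u_1\ll\dots\ll u_l$ in $\Rs$. There is a system $\A$ with a point $p$ and germs $v_1,\dots,v_l\in\A(\R)$ such that each $v_j(p)-u_j$ is finite and $\A$ contains $G(v_1,\dots,v_l)$ for every admissible $G$.
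\end{prop}

\begin{proof}
Choose an infinite $u_0>0$ with $u_j>2u_0u_{j-1}$ for $1\le j\le l$. We construct systems $\A_j$ satisfying the assertion for $u_1,\dots,u_j$, whose monomials are each $O(e^{Cv_j})$ for some $C$. We start with $\A_0=\HH_0$, $v_0=s$ and the point $u_0$. The first coordinate will always be $s$.

We carry one more property through the induction. Let $S$ be a finite set of elements of the system, represented on $V\in\F$. An analytic curve $\gamma:(R,\infty)\to V$, parametrized by $s$, is {\it $j$-adapted} to $S$ if the ray system $\HH_\gamma$ of $(v_1\circ\gamma,\dots,v_j\circ\gamma)$ is defined and contains $F\circ\gamma$ for all $F\in S$. The property is the following.

\smallskip
\noindent (R$_j$) {\it For all such $S$ and $V$, some $V'\in\F$ contained in $V$ is a union of curves which are $j$-adapted to $S$.}
\smallskip

\noindent It is trivial for $\A_0$. Suppose that $\A_{j-1}$ has been constructed and satisfies (R$_{j-1}$).

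{\it Step 1: adjoining $v_j$.} If $u_j-\phi(p)$ is finite for some $\phi\in\A_{j-1}(\R)$, put $v_j=\phi$ and $\mathcal B=\A_{j-1}$. Otherwise let $\mathcal B$ be the system given by Proposition \ref{adjunction} for $t^*=u_j$, and put $v_j=t$. If a new monomial $\n=|t-\phi|$ appears, then $1\le\n\le v_j+|\phi|$. The inequality $v_j>sv_{j-1}$ holds at the point, and hence for the germs. Thus $\mathcal B$ satisfies (E1)--(E3).

We check (R$_{j-1}$) for $\mathcal B$ when $t$ has been adjoined. Write the elements of $S$ in the form (\ref{expression}). Shrink $V$ to a band $\phi_1<t<\phi_2$, with $\phi_1$ finite, on which these formulas hold and the argument of each $\Phi$ stays in a closed ball inside its domain. In Case 1 we also require $\n>0$ on the band. Only finitely many elements of $\A_{j-1}$ occur in the formulas and in the bounds of the band. Apply (R$_{j-1}$) to them, and lift each of the resulting curves by
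$$t=(1-\vartheta)\phi_1+\vartheta\phi_2\quad(0<\vartheta<1),$$
or by $t=\phi_1+\vartheta$ ($\vartheta>0$) if $\phi_2=+\infty$. Here $\vartheta$ is a constant. The lifts fill a band belonging to the filter.

Along a lift $\gamma$, the germs $t$, $\m$, $F$ and $\zeta_i$ of (\ref{expression}) lie in $\HH_\gamma$. The argument of $\Phi$ need not be small along $\gamma$. However, it is bounded, so it has a limit in the closed ball, and (A3) applies in $\HH_\gamma$. Hence $\gamma$ is $(j-1)$-adapted to $S$.

{\it Step 2: adjoining the exponential.} Put $v=v_j$ and $\A_j=\mathcal B[v]$. We claim that for each $F\in\A_j(B)$ there are a connected open $V\in\F$ and a finite set $S$ of elements of $\mathcal B$ with these two properties:
\begin{enumerate}
\item[(a)] $F$ and all its coefficients $F_\alpha$ have analytic representatives on the same set $V$;
\item[(b)] if a curve $\gamma$ in $V$ is $(j-1)$-adapted to $S$, then $F\circ\gamma$ lies in the ray system $\HH_\gamma[v\circ\gamma]$, and its coefficients are $F_\alpha\circ\gamma$.
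\end{enumerate}
We always include $v$ in $S$ and require $v>sv_{j-1}$ on $V$, so that this ray system is defined. Note that, by (a), a coefficient which is zero as a germ vanishes on all of $V$.

The claim is proved by induction on the construction of $F$. It is clear for elements of $\mathcal B$. For $G(v_1,\dots,v_j)$, with $G$ admissible on $\Omega_C^j$, choose $V$ on which all $v_i>C$. All the maps $G_{\alpha,i}$ are defined on $\Omega_C^{j-1}$, so formula (\ref{coefG}) is valid on $V$ and along $\gamma$. Linear combinations, pairs and components cause no difficulty. For multiplication by $\m e^{\alpha v}$, add $\m$ to $S$.

Now suppose that the claim holds for $F$, that $F\to b$, and that $\Phi$ is analytic near $b$. Then $F_\alpha=0$ on $V$ for $\alpha<0$. Shrink $V$ so that $F$ and $F_0$ stay in a closed ball inside the domain of $\Phi$. Then $\Phi(F)$, $\Phi(F_0)$ and all the sums (\ref{coefPhi}) are analytic on $V$. Along $\gamma$, the germ $F\circ\gamma$ has a limit in that ball. Hence $\Phi(F\circ\gamma)$ lies in $\HH_\gamma[v\circ\gamma]$, and its coefficients are given by the same formulas. This proves the claim.

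The claim and Step 1 give (R$_j$) for $\A_j$. Suppose that $F$ has zero expansion, and take $V$ and $S$ as in the claim. For each curve $\gamma$ as in (b), the germ $F\circ\gamma$ has zero expansion. It vanishes by Proposition \ref{ray}, and by analyticity $F$ vanishes on the whole curve. By Step 1 such curves fill a member of $\F$, so $F=0$. Lemma \ref{expansions} now shows that $\A_j$ is a system, with the required bound on monomials.
\end{proof}

\begin{prop}\label{components}
Let $Y\subset\R^n$ be defined by finitely many polynomial equations and finitely many conditions
$$(w,z)\in[r,\infty)^m\times Q,\qquad x_i=g(w,z),$$
where $w,z$ are tuples of coordinates and $g$ is one of the functions generating $\Radm$. Then $Y$ has finitely many connected components.
\end{prop}

\begin{proof}
Otherwise choose points $x^{(1)},x^{(2)},\dots$ in distinct components. They define a point $x^*$ in the ultrapower given by a non-principal ultrafilter on $\N$. Let $w^*$ be the tuple of all those coordinates of $x^*$ which occur in the role of $w$ in some condition. They are positive.

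Their real span, modulo finite elements, has a basis $1\ll u_1\ll\dots\ll u_l$. So $w^*-Mu$ is finite for a real matrix $M$, in which the last non-zero entry of each non-zero row is positive. Replace $u_j$ by $u_j-Tu_{j-1}$ for all $j\ge2$. This replaces $M_{ih}$ by $\sum_{j\ge h}M_{ij}T^{j-h}$. Taking $T\in\R$ large, we may assume that $M$ has non-negative entries.

Take the system of Proposition \ref{tower}, and use Proposition \ref{adjunction} to adjoin in turn each coordinate of $x^*$ which is not yet present. We obtain a system $\A$, a point $p$, and a germ $\chi\in\A(\R^n)$ with $\chi(p)=x^*$.

Consider one of the conditions, and keep the letter $M$ for the corresponding rows. The germs $w\circ\chi-Mv$ and $z\circ\chi$ are finite at $p$, so they have limits $w^0$ and $z^0\in Q$. If the $i$-th row of $M$ is zero, then $w_i^0\ge r$. By Lemma \ref{basic}(c), the function
$$g(Mv+w^0+\delta,\,z^0+\delta')$$
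is admissible in $v\in\Omega_{C'}^l$ for large $C'$, with analytic variables $(\delta,\delta')$ in a small polydisc. It therefore gives an element of $\A$. Evaluating it at the small germs $\delta=w\circ\chi-Mv-w^0$ and $\delta'=z\circ\chi-z^0$, we see that $g(w,z)\circ\chi\in\A(\R)$.

Thus all equations and inequalities defining $Y$ become relations in the ordered field $\A(\R)$. They hold at $p$, and hence on a connected $V\in\F$. Then $\chi(V)$ is a connected subset of $Y$ containing $x^{(\nu)}$ for infinitely many $\nu$, a contradiction.
\end{proof}

\begin{thm}\label{ominimal}
The structure $\Radm$ is o-minimal.
\end{thm}

\begin{proof}
Using $r+x^2$ and $2x/(1+x^2)$, we can map a Euclidean space onto $[r,\infty)^m\times Q$ by a rational map without real poles. Composing the generators of $\Radm$ with these maps gives everywhere defined analytic functions which generate the same structure. Let $\mathfrak F$ be the family obtained from these functions and the polynomials by composition and by reciprocals of nowhere vanishing functions.

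The partial derivatives of an admissible function are admissible on a slightly smaller domain, which still contains $[r,\infty)^m\times Q$. So $\mathfrak F$ is stable under partial derivatives. By introducing a variable for each step in the construction of a function in $\mathfrak F$, we write its zero set as the projection of a set $Y$ as in Proposition \ref{components}. Theorem \ref{criterion} now applies.
\end{proof}

\begin{remark}
In the chart $w=-\log x$, Ilyashenko's almost regular germs are admissible functions of one variable. They include the transition maps at hyperbolic saddles of planar analytic vector fields (cf. \cite{Ilyashenko}). So Theorem \ref{ominimal} applies to these maps without the non-resonance condition of \cite{KRS}.
\end{remark}

\section{Admissible functions and parameter integrals}\label{sectionintegrals}

From now on $C=0$, so that admissible functions are defined on products of half-planes. Consider the functions on $\R^n$ which vanish outside a power-subanalytic set $X$ and are given on $X$ by
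\begin{equation}\label{generator}
A(x)\,g(\log a_1(x),\dots,\log a_m(x),c(x)).
\end{equation}
Here $g$ is admissible on $\Omega_0^m\times U$, the maps $A,a_i,c$ are power-subanalytic, $\inf a_i>1$, and $c(X)$ is relatively compact in $U$. Let $\mathcal I_n$ be the space of finite sums of such functions. It contains the power-subanalytic functions, and its elements are definable in $\Radm$. Our main result is the following.

\begin{thm}\label{main}
{\rm (a)} For every $f\in\mathcal I_{n+l}$ there is $F\in\mathcal I_n$ such that $F(x)=\int_{\R^l}f(x,y)\,dy$ whenever $f(x,\cdot)$ is integrable.

{\rm (b)} Let $f:\R^n\times\R^l\to\R$ be definable in $\Rpow$. Then the set of $x$ for which $f(x,\cdot)$ is integrable, and the function $\int f(x,y)\,dy$ on this set, are definable in the o-minimal structure $\Radm$.
\end{thm}

The small divisors are dealt with in the next lemma. A decomposition of given order meets only finitely many of them, so their size plays no role.

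\begin{lem}\label{convolution}
{\rm (a)} If $J(w,\xi,\xi',z)$ is admissible in $(w,\xi,\xi')$, then $\int_0^LJ(w,\xi,L-\xi,z)\,d\xi$ is admissible in $(w,L)$.

{\rm (b)} Let $J(w,\xi,z)$ be admissible in $(w,\xi)$ and let $\rho\in\R$. As $L\to+\infty$, with $(w,z)$ fixed,
$$\int_0^Le^{\rho\xi}J(w,\xi,z)\,d\xi=\sum_{\kappa\ge0,\ i\ge0}J_{\kappa,i}(w,z)L^ie^{\kappa L}+o(1),$$
where the sum is finite and $J_{0,0}$ is admissible.
\end{lem}

\begin{proof}
For (a), integrate along the segment from $0$ to $L$. Consider a term of a decomposition of order $a$. Up to the factor $w^\beta e^{-\alpha\cdot w}$, it is $\xi^i\xi'^je^{-\mu\xi-\mu'\xi'}h$.

If $\mu,\mu'\ge a$, the substitution $\xi=tL$ shows that the integral is $L^{i+j+1}e^{-aL}$ times a bounded function. If $\mu,\mu'<a$, then $h$ does not depend on $\xi,\xi'$, and the integral is $h$ times a combination of the functions $L^ke^{-\mu L}$ and $L^ke^{-\mu'L}$.

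By symmetry there remains the case $\mu\ge a>\mu'$, in which $h$ does not depend on $\xi'$. By Cauchy's theorem the integral equals
$$e^{-\mu'L}\Big(\int_0^{+\infty}-\int_L^{L+\infty}\Big)\xi^i(L-\xi)^je^{-(\mu-\mu')\xi}h(w,\xi,z)\,d\xi.$$
The first part is $e^{-\mu'L}$ times a polynomial in $L$ whose coefficients are bounded and independent of $L$. The second is $e^{-\mu L}$ times a polynomial in $L$ whose coefficients are bounded functions of $(w,L,z)$. In no case does a dependence on a new variable $w_i$ appear. So we obtain a decomposition of order $a$.

For (b), take a decomposition of order $a>\rho$. The terms in which the exponent of $e^{-\xi}$ is at least $a$ are integrable on $(0,\infty)$, and the others are elementary. This gives the expansion, together with a decomposition of $J_{0,0}$ of order $a$. The function $J_{0,0}$ does not depend on $a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
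By Fubini's theorem it suffices to prove (a) for $l=1$. Partition $\R^{n+1}$ compatibly with the sets $X$ of the terms of $f$. On each piece, apply Theorem \ref{preparation} to all the functions $A$, $1/a_i$ and the components of $c$ in these terms. Graphs do not contribute to the integral, so we fix one of the other cells.

The factors $b(x)\tilde y^\rho$ of the functions $1/a_i$ and of the components of $c$ are bounded. We append them to $\psi$. After partitioning the base, we may assume that each component of $\psi$ has constant sign, and we drop the components which are zero. Take $u=\log\tilde y$ as the variable of integration. The integrand becomes a sum of terms
\begin{equation}\label{prepared}
b(x)e^{\rho u}\,U_0(\psi)\,g(\log a,c),\qquad 1/a_i=\psi_{j(i)}U_i(\psi),
\end{equation}
where $c$ and the positive functions $U_i$ are analytic in $\psi$ near the closure $K$ of the image of $\psi$.

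Next we localize at a point $\psi^0\in K$. Put $\psi_j=\pm\epsilon e^{-w_j}$ if $\psi^0_j=0$, using the sign of $\psi_j$, and put $\psi_j=\psi_j^0e^{z_j}$ otherwise. Then $\log a_i$ equals $\Theta_i(\psi)$ or $w_{j(i)}+\Theta_i(\psi)$, with $\Theta_i$ holomorphic and bounded on a polydisc about $\psi^0$ which is independent of $\epsilon$. We can arrange that $\re\Theta_i>0$ there: in the first case because $\inf a_i>1$, and in the second by taking $\epsilon$ small. By Lemma \ref{basic}(c) and (d), for small $\epsilon$ each product $U_0(\psi)g(\log a,c)$ is an admissible function $H(w,z)$, defined for $\re w_j>0$ and $|z_j|<2\delta$. We take $\delta>0$ so small that $2\delta<|\lambda|$ for every non-zero exponent $\lambda$ of $\tilde y$ in $\psi$.

The conditions $w_j\ge1$, $|z_j|\le\delta$ say that $\psi$ lies in a certain box about $\psi^0$. Finitely many such boxes cover $K$. Cut along the hyperplanes which bound them. Since the components of $\psi$ are monotone in $u$, the preimage of each piece has intervals as fibers. Cutting also at $u=0$, and changing the sign of $u$ if necessary, we reduce to integration over intervals
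$$u=u_0(x)+\xi,\qquad 0<\xi<L(x).$$
Here $e^{u_0}$ is power-subanalytic, and so is $e^L$ where $L$ is finite. On such an interval
$$w=w^0(x)+\lambda\xi,\qquad z=z^0(x)+\lambda'\xi,\qquad w_j\ge1,\quad |z_j|\le\delta,$$
with constant vectors $\lambda,\lambda'$. The functions $e^{w^0_j}$ and $z^0_j$ are power-subanalytic, the latter because they involve only a restricted logarithm. Up to a power-subanalytic factor depending on $x$, each term (\ref{prepared}) is $e^{\rho\xi}H(w,z)$. We divide the base into three parts.

Suppose that $L<1$. Then $L$ is power-subanalytic. Dividing the interval into a fixed number of equal parts, we can make $L$ as small as we like. By Lemma \ref{basic}(c), the function
$$(\omega,z,L)\mapsto\int_0^Le^{\rho\xi}H\big(\omega+(\tfrac12,\dots,\tfrac12)+\lambda\xi,\ z+\lambda'\xi\big)\,d\xi$$
is admissible in $\omega$, with analytic variables $z$ and $L$, for $|z_j|<3\delta/2$ and $|L|$ small. Substituting $\omega_j=w_j^0(x)-\frac12$, $z=z^0(x)$ and $L=L(x)$ gives a function of the form (\ref{generator}).

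Suppose that $1\le L<\infty$. Then $\lambda'=0$ by the choice of $\delta$. Let $\omega_j(x)\ge1$ be the smaller of the values of $w_j$ at the two ends of the interval. Denoting positive and negative parts by superscripts $\pm$, we have
$$w=\omega+\lambda^+\xi+\lambda^-(L-\xi),\qquad e^{\rho\xi}=e^{\rho^+L}e^{-\rho^-\xi-\rho^+(L-\xi)}.$$
By Lemmas \ref{basic}(c) and \ref{convolution}(a), the integral is $e^{\rho^+L}$ times an admissible function of $(\omega,L)$ with analytic variables $z^0$. This is again of the form (\ref{generator}).

Suppose that $L=\infty$. Then $\lambda'=0$ and all $\lambda_j\ge0$. Apply Lemma \ref{convolution}(b) to each of the functions $H(w^0+\lambda\xi,z^0)$. The separate terms need not be integrable. However, if $f(x,\cdot)$ is integrable, then the sum of their expansions has a finite limit, and this limit is the sum of the constant terms. Each constant term has the form (\ref{generator}). This proves (a).

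For (b), apply (a) to the power-subanalytic function of $(x,T,y)$ which equals $\min(|f(x,y)|,T)$ for $|y|\le T$ and is zero otherwise. Its integral in $y$ is definable in $\Radm$. This integral is bounded as $T\to\infty$ exactly when $f(x,\cdot)$ is integrable. Hence the set of such $x$ is definable, and on it the integral of $f$ is given by (a). The structure $\Radm$ is o-minimal by Theorem \ref{ominimal}.
\end{proof}

\begin{example}\label{example}
Let $\lambda>0$ be irrational. For $0<x<1$ put $w=-\log x$ and
$$F(x)=\iint_{x<y'<y<1}\frac{dy'\,dy}{y'y\,(1-y/2)(1-(x/y)^\lambda/2)}.$$
Expanding the integrand gives
$$F(x)=\frac{w^2}2+\sum_{(i,j)\ne(0,0)}2^{-i-j}\Big(\frac{w\,x^{\lambda j}}{i-\lambda j}-\frac{x^{\lambda j}-x^i}{(i-\lambda j)^2}\Big).$$
The coefficient of $wx^{\lambda j}$, $j\ge1$, in the asymptotic expansion is $\sum_i2^{-i-j}/(i-\lambda j)$. If $|i-\lambda j|<e^{-j^2}$ for infinitely many pairs $(i,j)$, then the series which multiplies $w$ diverges for every $x>0$. By Theorem \ref{main}, $F$ is nevertheless definable in $\Radm$.
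\end{example}

\end{document}
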